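# Parameter Scalings in Circle Maps with a Flat Spot

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monotone families of circle maps with a flat spot are studied for an arbitrary real critical exponent greater than 2. The rotation number functions of any two such families are shown to differ, near each irrational value, by a bi-Lipschitz change of parameter. For almost every rotation number this change is differentiable at the corresponding parameter. It follows that the Hausdorff dimension of the set of irrational parameters and the golden mean parameter scaling are universal. Also, the relation between parameter and geometric scalings known in the degenerate case is found to fail.

## 1 Introduction

### 1.1 Families with a flat spot

We consider one-parameter families of weakly order-preserving circle maps which are constant on one arc. Such maps occur as return maps of Cherry flows. If the maps increase with the parameter, the graph of the rotation number is a devil's staircase, with a step at each rational height. The question is how much of the fine structure of this staircase depends on the family.

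**Monotone families.** Fix a real number $\nu>2$. Our class consists of continuous degree one circle maps $f$ for which there is an open arc $U$ with these properties:

1. $f(U)$ is a single point $c$.
2. Outside $\overline U$ the map is $C^\infty$ and $f'>0$.
3. Next to each endpoint of $U$ we have $|f(x)-c|=r^\nu k(r,r^\nu)$. Here $r=r(x)=\operatorname{dist}(x,U)$, and $k$ is a positive $C^\infty$ function which may differ on the two sides.

Condition 3 includes the forms $h(r^\nu)$ and $h(r)^\nu$, with $h$ a smooth diffeomorphism. In a *family*, $U$ and $\nu$ are fixed and the other data depend smoothly on the parameters. A family $f_t$ is *monotone* if $\partial_tf_t>0$. The basic example is $f+t$.

**Basic notations.** The rotation number is $\rho(f)$. A parameter is called *irrational* if its rotation number is. Given such a parameter $t_0$, let $p_n/q_n$ be the convergents of $\rho(f_{t_0})$, and let $I_n$ be the interval on which $\rho(f_t)=p_n/q_n$. Following [7], the parameter and geometric scalings are
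$$\delta_n=\frac{|I_n|}{|I_{n-2}|},\qquad \sigma(n)=\frac{\operatorname{dist}(f_{t_0}^{q_n}U,U)}{\operatorname{dist}(f_{t_0}^{q_{n-2}}U,U)}.$$

The letters $K$ and $\theta\in(0,1)$ denote constants which may change from line to line. We write $x\lesssim y$ for $x\le Ky$, and $x\approx y$ for $x\lesssim y\lesssim x$.

**A summary of earlier work.** For maps which expand outside the flat spot, the irrational parameters have Hausdorff dimension zero [17].

Graczyk, Świątek, Tangerman and Veerman [7] found a transition at the exponent 2. For $\nu\le2$ the scalings $\sigma(n)$ tend to zero, and for $\nu>2$ and bounded type they do not. Palmisano [14] removed the bounded type assumption for $\nu\ge3$.

In the degenerate case, Tangerman and Veerman [16] related the two kinds of scalings at the golden mean. As noted in [7], their arguments give $\delta_n\sim\sigma(n-1)^\nu$ for $\nu\le 2$. Martens and Palmisano [11] classified the golden mean maps with $1<\nu<2$ up to smooth conjugacy. For $\nu>2$ it was conjectured in [7] that $\delta_n$ has a universal limit, and it was suggested that the relation with $\sigma$ persists.

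For critical circle maps, a universal dimension of the set of irrational parameters was observed numerically in [8]. Graczyk and Świątek [6] bounded it between $1/3$ and $1$. Hyperbolicity of renormalization is due to Yampolsky [18]. His methods are complex-analytic, and they have been extended to exponents close to odd integers [5].

### 1.2 Statement of results

Let $a_n$ denote the partial quotients of the rotation number.

**Theorem 1.** *Let $f_t$ and $\tilde f_t$ be monotone families with the same exponent $\nu>2$. Suppose that $\rho(f_{t_0})=\rho(\tilde f_{\tilde t_0})$ is irrational. Then there is a bi-Lipschitz homeomorphism $H$ between neighborhoods of $t_0$ and $\tilde t_0$ such that*
$$\rho(\tilde f_{H(t)})=\rho(f_t).$$
*If $\log a_n=o(n)$, then $H$ is differentiable at $t_0$. If the $a_n$ are bounded, then for some $\beta>0$*
$$H(t)=\tilde t_0+H'(t_0)(t-t_0)+O(|t-t_0|^{1+\beta}).$$

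**Theorem 2.** *For each $\nu>2$ there is a number $D(\nu)\in(1/3,1)$ with the following property. In every monotone family with exponent $\nu$ and non-constant rotation number, the irrational parameters have Hausdorff dimension $D(\nu)$.*

**Theorem 3.** *At the golden mean parameter of a monotone family with $\nu>2$, the sequences $\delta_n$ and $\sigma(n)$ converge exponentially fast to positive limits $\delta$ and $\sigma$ which depend only on $\nu$. Moreover, $\delta<\sigma^\nu$.*

**Comments.** Theorem 3 proves the conjecture of [7] on parameter scalings for our families, and disproves the suggested relation. Our maps are smoother than those of [7], and the flat spot does not move within a family. The condition $\log a_n=o(n)$ holds for almost every rotation number. We do not prove differentiability without it.

The proof is real-variable. We join the two families by a path and describe the deformation by a vector field. This field is pulled back repeatedly, as in Thurston's algorithm [2], and is measured in the $H^{3/2}$ norm, which is the Weil–Petersson norm of [13]. The key fact is Lemma A.1: for $\nu>2$, pulling back through the flat spot decreases this norm. The threshold in that lemma is exactly the exponent of the transition found in [7].

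### 1.3 Technical tools

**Levels.** Preimages of $U$ are called *gaps*. At level $n$ we have an arc $C_n\ni c$, made of two closed intervals $A_n,B_n$ and a gap $G_n$ between them. The return map $\psi_n$ equals $f^{q_n}$ on $A_n$ and $f^{q_{n-1}}$ on $B_n$. The point $c$ cuts $C_n$ into two *halves*. The map $\psi_n$ sends each of $A_n,B_n$ onto the half at the opposite end of $C_n$, taking the outer endpoint to $c$.

At level 0 we put $C_0=S^1\setminus U$, $G_0=f^{-1}U$ and $q_0=q_{-1}=1$, and we name the intervals so that $c\in A_0$.

Suppose that $c$ is interior to $A_n$. Measure distance from the outer endpoint of $A_n$, so that $A_n=[0,x_0]$, $C_n=[0,x_{-1}]$ and $c=d$. With $\psi=\psi_n|A_n$, put
$$x_i=\psi^{-1}(x_{i-1}),\qquad \Delta_i=[x_i,x_{i-1}]\tag{1.1}$$
as long as $x_{i-1}>d$. If $x_a\le d$ for some $a$, then level $n+1$ is defined, with *digit* $a_{n+1}=a$ and
$$C_{n+1}=[0,x_{a-1}],\quad B_{n+1}=[0,x_a],\quad G_{n+1}=\psi^{-a}G_n,\quad A_{n+1}=\psi^{-a}B_n .$$

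This is the usual continued fraction algorithm. All levels are defined exactly when $\rho$ is irrational, and then $\min(\rho,1-\rho)=[a_1+1,a_2,\dots]$. From now on $a_n$ and $q_n$ are indexed in this way.

The *holes* of level $n$ are the intervals of the two *towers* $f^jA_n$, $j<q_n$, and $f^jB_n$, $j<q_{n-1}$. They are separated by the first $q_n+q_{n-1}$ gaps. The last hole of each tower is adjacent to $U$. The level of a gap is the first level at which it appears.

**Distortion.** Write $Nf=f''/f'$, and $Sf$ for the Schwarzian derivative. Near $U$, in the coordinate $r$,
$$Nf=\frac{\nu-1}{r}+\beta(r),\tag{1.2}$$
where $\beta,\beta',r\beta''$ and their parameter derivatives are bounded. Thus $Sf\le K$ everywhere, and $Sf\le-1/(Kr^2)$ near $U$. We use the following standard facts. Their constants are uniform in compact families, since they come from the local bounds on $f$.

*The cross-ratio inequality* [15, 7]. For consecutive intervals put
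$$\mathbf{Cr}(L,M,R)=\frac{|L||R|}{|L\cup M||M\cup R|}.$$
Consider a chain of triples, each mapped onto the next, which covers the circle with bounded multiplicity and whose middle intervals avoid $U$. Along the chain, $\mathbf{Cr}$ grows at most by a bounded factor.

*The Koebe principle* [12, Ch. IV]. Let $f^n$ be a diffeomorphism on $T\supset J$, with $\sum_{j<n}|f^jT|\le K$. Suppose that both components of $f^n(T\setminus J)$ have length $\gtrsim|f^nJ|$. Then $|Nf^j|\lesssim1/|J|$ for all $j\le n$, on a neighborhood of $J$ of size $\approx|J|$.

*Negative Schwarzian.* For a vector field $v$ put $\psi^*v=(v\circ\psi)/\psi'$. A diffeomorphism $\psi:P\to P'$ with $S\psi\le0$ does not decrease the hyperbolic metric. Also, with $y=\psi(x)$,
$$|(\psi^*v)'(x)|\le|v'(y)|+\frac{2|v(y)|}{\operatorname{dist}(y,\partial P')}.\tag{1.3}$$

**The Composition Lemma** (compare [10]). Let $\phi$ be a composition of diffeomorphisms $\phi_j$ of $[0,1]$ depending on $s$, with $\sum\|N\phi_j\|_{C^{k+1}}\le K$. Then $\phi^{\pm1}$ are bounded in $C^{k+3}$, and
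$$\|\partial_s\phi\|_{C^{k+2}}\lesssim\sum_j\|\partial_sN\phi_j\|_{C^k}.$$
Indeed, the chain rule for $N$ bounds all partial compositions, and $\partial_s\phi=\sum_j(\phi_{>j}'\circ\phi_{\le j})(\partial_s\phi_j\circ\phi_{<j})$.

**Standing assumptions.** Until Section 4.2 we fix an irrational $\rho$ and a family $f_{s,t}$, $(s,t)\in[0,1]\times[t_-,t_+]$. We assume $\partial_tf>0$ and $\rho(f_{s,t_-})<\rho<\rho(f_{s,t_+})$.

We consider only parameters whose digits begin with a long initial word $w_0$ of the digits of $\rho$, and which lie near the curve $\rho(f_{s,t})=\rho$. The later digits are arbitrary. By compactness, any fixed finite set of levels has bounded geometry once $w_0$ is long enough. So we work at levels beyond a large $n_0$. Lengthening $w_0$ does not spoil constants already obtained.

## 2 Estimates valid for any rotation number

### 2.1 Geometric bounds

The first lemma is the shortest arc argument of [15, 7], arranged to cover rational parameters too.

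**Lemma 2.1.** *If level $n$ is defined, both gaps adjacent to $A_n$ have length $\gtrsim|A_n|$, and the Koebe principle applies to $f^{q_n-1}$ on $A_n$.*

**Proof.** Put $q=q_{n-1}$, $q'=q_n$ and $c_i=f^i(U)$. Suppose that $B_n$ is to the left of $A_n$. The points $c_1,\dots,c_{q+q'}$ cut the circle into long arcs $[c_i,c_{i+q}]$, $i\le q'$, and short arcs $[c_{i+q'},c_i]$, $i\le q$. No two short arcs are adjacent. The next $q'$ points of the orbit fall one into each long arc.

Let $M$ be the shortest long arc. Let $L$ and $R$ extend from it through the nearest long arcs. Then $\mathbf{Cr}(L,M,R)\ge1/4$. Pull the triple back until its middle interval is $[c_1,c_{1+q}]$.

The original triple contains boundedly many of $c_1,\dots,c_{q+2q'}$. Hence each pullback contains boundedly many of $c_1,\dots,c_{q'}$. The middle intervals start at distinct points of this set, so the multiplicity is bounded. Therefore the right interval $R_1$ of the last pullback has length $\gtrsim|[c_1,c_{1+q}]|$.

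Let $M_0$ run from $U$ to $c_q$, and let $R_0$ be the adjacent preimage of $R_1$. The power law gives $\mathbf{Cr}(U,M_0,R_0)\gtrsim1$. Pull this triple back $q-1$ times, with the same bound on multiplicity. We find that the gap at the outer end of $B_n$ has length $\gtrsim|\psi_nA_n|$.

One more preimage shows that both gaps adjacent to $f^{q_n-1}A_n$ have length $\gtrsim|f^{q_n-1}A_n|$. Now apply the Koebe principle to $A_n$ together with its two gaps. $\Box$

**Proposition 1.** *Suppose that level $n$ is defined. Then*
$$|A_n|\approx|\psi_nA_n|\approx|G_n|\approx|C_n|\approx|C_{n-1}|.$$
*If level $n+1$ is defined too, or if $c$ is the inner endpoint of $B_n$, then also $|B_n|\approx|\psi_nB_n|\approx|C_n|$.*

**Proof.** We derive the recursion of [7] with an error that does not depend on the digits. Let $\mu_k,\lambda_k,e_k$ be the logarithms of the ratios of $|C_k|$ to $|A_k|,|B_k|,|\psi_kB_k|$ respectively.

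Consider the step (1.1) from level $k$, with $|C_k|=1$. By Lemma 2.1,
$$\psi(x)-d\approx(x/x_0)^\nu,\qquad|N\psi(x)|\lesssim1/x .$$
Also $\psi(x)>x$, since the step terminates.

Put $y_i=-\log x_i$ and $b_k=\nu^{-a}$. Then $y_{i+1}\ge\mu_k+y_i/\nu-K$. The reverse inequality, with $+K$, holds as long as $x_i\ge2d$. Consequently
$$y_i\ge\frac{1-\nu^{-i-1}}{1-\nu^{-1}}\mu_k-K,\qquad e_k\le\frac{\mu_k}{1-\nu^{-1}}+K.\tag{2.1}$$
If $c\in A_{k+1}$, then $d\approx x_{a-1}$ by Lemma 2.1, and the second bound improves to
$$e_k\le\frac{1-b_k}{1-\nu^{-1}}\mu_k+K.\tag{2.2}$$
From $x_{a-1}-d\approx(x_a/x_0)^\nu$ and (2.1) we get
$$\lambda_{k+1}=y_a-y_{a-1}\le e_{k+1}/\nu+b_k\mu_k+K.\tag{2.3}$$

Next we show that $|\Delta_a|\approx x_{a-1}$. We have $\psi(x)-d\lesssim(x/x_a)^\nu|\Delta_a|$, and the left side is $\gtrsim d$ at $x=\min(2d,x_0)$. So $|\Delta_a|\gtrsim d$ when $x_a\ge d/2$. This is obvious when $x_a<d/2$. Since $x_a\le d$, the claim follows.

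Now follow the fraction of $\Delta_i$ occupied by $\psi^{-i}B_k$. In one step its logarithm drops by at most $K\min(1,y_{i+1}-y_i)$. The bound 1 holds because this interval lies at the end of $\Delta_i$ where $\psi'$ is largest, up to a constant. By (2.1) and $y_{a-1}\le e_k$, the increments of $y_i$ up to $i=a-1$ have bounded sum after the first $K\log(2+\mu_k)$ steps. Thus
$$\mu_{k+1}\le\lambda_k+K\log(2+\mu_k).\tag{2.4}$$

Combining (2.2)–(2.4), for $k+2\le n$,
$$\mu_{k+1}\le\frac{1-b_k}{\nu-1}\mu_k+b_{k-1}\mu_{k-1}+K\log(2+\mu_k).$$
Since $b_k\le1/\nu$, we have $\frac{1-b_k}{\nu-1}+b_k\le\frac2\nu<1$. So for $\kappa>1$ close to 1, the quantity $Z_k=\mu_k+\kappa b_{k-1}\mu_{k-1}$ satisfies $Z_{k+1}\le\theta Z_k+K$.

Hence $\mu_k$ is bounded for $k<n$. By (2.1) and (2.3) so are $e_k$ and $\lambda_k$, and by (2.4) so is $\mu_n$. This gives all the claims except in the case where $c$ is the inner endpoint of $B_n$. In that case $B_n=\psi_nA_n$ and $\psi_nB_n\supset A_n$. $\Box$

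### 2.2 Return maps

For a hole $J$ not adjacent to $U$, put $\epsilon_J=|J|/\operatorname{dist}(J,U)$. Say that $J$ has *depth* $k$ if $fJ\subset C_k\setminus C_{k+1}$. All holes with $fJ\not\subset C_{n_0}$ are assigned one common bounded depth.

**Lemma 2.2.**

1. *Holes of level $n$ fill at most a fraction $K\theta^{n-k}$ of any hole of level $k$. The sum of $\epsilon_J$ over holes of level $n$ and depth $k$ is at most $K\theta^{n-k}$.*
2. *Suppose all the bounds of Proposition 1 hold at level $n$. In the coordinate $(x-c)/|C_n|$, each branch of $\psi_n$ has the form $\pm\Phi^\nu$, with $\Phi^{\pm1}$ bounded in $C^3$. Moreover, $S\psi_n<0$.*
3. *In the step (1.1), with $|C_n|=1$, we have $|\Delta_i|\approx\min(i+1,a+1-i)^{-2}$. For large $a$ there is a point $x_*$ with $\psi'(x_*)=1$, $\psi''(x_*)\approx1$ and $\psi(x)-x\approx a^{-2}+(x-x_*)^2$.*

**Proof.** The gap $G_{k+1}$ takes a definite part of $A_k$, and bounded distortion carries this along the tower. The holes in the tower of $B_k$ belong to the tower of $A_{k+1}$. So a definite fraction is lost every two levels. A hole of depth $k$ lies at distance $\gtrsim|C_k|^{1/\nu}$ from $U$, inside a hole of level $k$ of length $\lesssim|C_k|^{1/\nu}$. This proves 1.

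For 2, rescale all holes to $[0,1]$. The nonlinearity of $f|J$ then has $C^2$ norm $\lesssim\epsilon_J$, so the Composition Lemma applies. The last factor of $\Phi$ is a rescaling of $r\,k(r,r^\nu)^{1/\nu}$. It is bounded in $C^3$, and its fourth derivative is $O(1/r)$. For $J=A_n$ or $B_n$, the chain rule gives
$$|J|^2S\psi_n\le K\sum_j|f^jJ|^2-1/K,$$
which is negative for $n\ge n_0$.

Part 3 is Yoccoz's lemma (see [3]). The function $\psi(x)-x$ is $\approx1$ at both ends of $A_n$, and its minimum is small when $a$ is large. The function $(\psi')^{-1/2}$ is convex. It first equals 1 at the minimum point $x_*$, and later drops definitely below 1. Hence $\psi''(x_*)\approx1$, and there is no other interior local minimum. So $\psi(x)-x\approx\varepsilon+(x-x_*)^2$, where $\varepsilon$ is the minimum. Counting steps gives $a\approx\varepsilon^{-1/2}$ and the lengths $|\Delta_i|$. $\Box$

## 3 Controlled deformations: an energy estimate

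Let $e$ be an endpoint of $f^{-k}U$. For either parameter,
$$\partial(c-e)=\partial c+\sum_{j=1}^{k}\frac{\partial f(f^{j-1}e)}{Df^j(e)}.\tag{3.1}$$
For $\partial=\partial_t$ all terms are positive.

Fix a word $w$ of length $N$ extending $w_0$. There is a smooth curve $t=t_w(s)$ along which the digits are $w$ and $c$ is the inner endpoint of $B_N$. By (3.1), $|t_w'|\le K$. In this section a dot denotes the derivative along this curve. Constants do not depend on $w$.

In the coordinate of Lemma 2.2(2), define on $A_n\cup B_n$
$$\alpha_n=-\dot\psi_n/\psi_n'=-\dot\Phi/\Phi',\qquad E_n=\|\alpha_n\|_{C^2}.$$
A moving point $x$ and its image $y$ satisfy $\dot x=\dot y/\psi_n'(x)+\alpha_n(x)$.

Let $\hat\Phi$ be $\Phi$ rescaled to a diffeomorphism of $[0,1]$. Then $E_n$ is comparable to the sum of the speeds of the four endpoints of $A_n,B_n$ and the $C^2$ norms of the two variations $\dot{\hat\Phi}$.

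**Proposition 2.** *If $w_0$ is long enough, then $E_n\le K\theta^n$ for $n_0\le n\le N$.*

### 3.1 Variation of the geometry

**Lemma 3.1.** *Let $J\subset C_n$ be a hole or gap of level $m\le N$. In the coordinate of level $n$, the speeds of its endpoints and $|(\log|J|)^{\cdot}|$ are at most $K\sum_{i=n}^mE_i$.*

**Proof.** We first treat one step; compare the saddle-node estimates in [9]. Put $E=E_n+E_{n+1}$. The arcs $C_n$ and $C_{n+1}$ share a half, so their ratio varies at rate $O(E)$. The velocities $V_i$ of the points $x_i$ therefore satisfy
$$V_0,V_a=O(E),\qquad V_i=\psi'(x_{i+1})V_{i+1}+\dot\psi(x_{i+1}).$$
We claim that $|V_i-V_{i+1}|\lesssim E|\Delta_i|$. This is clear for bounded $a$.

For large $a$, subtract a constant $\gamma$ from all $V_i$. This replaces $\dot\psi$ by $\dot\psi+\gamma(\psi'-1)$. Choose $\gamma=O(E)$ so that this function has zero derivative at $x_*$. At $x_{i+1}$ it then equals $\beta_0+O(E|\Delta_i|)$, with $\beta_0$ independent of $i$. With $D_i=1/D\psi^i(x_i)\approx|\Delta_i|$ we get
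$$\frac{V_i-\gamma}{D_i}-\frac{V_{i+1}-\gamma}{D_{i+1}}=\frac{\beta_0}{D_i}+O(E).$$

Summing over $i$ gives $|\beta_0|a^3\lesssim Ea$. So every increment is $O(E)$. Hence $|V_i-\gamma|\lesssim E/j$, where $j=\min(i+1,a+1-i)$. Since $|\psi'(x_i)-1|\lesssim1/j$, the claim follows.

Apply the Composition Lemma to the maps $\Delta_{i+1}\to\Delta_i$. It shows that each map $\pi=\psi^j|\Delta_a$, $0\le j\le a$, written in the coordinates of levels $n+1$ and $n$, satisfies
$$|N\pi|\le K,\qquad|\dot\pi|+|(\log\pi')^\cdot|\lesssim E_n+E_{n+1}.$$
The same holds for the inclusion of $B_{n+1}$.

The interval $J$ is the image of $A_m$, $B_m$ or $G_m$ under a composition $\pi_n\circ\dots\circ\pi_{m-1}$ of such maps. Any $k$ consecutive factors have derivative at most $K\theta^k$, by Lemma 2.2(1). Differentiating the composition and the logarithm of its derivative proves the lemma. $\Box$

Put $\bar E_m=\theta^m+\sum_{i=n_0}^m\theta^{m-i}E_i$, with a fixed $\theta$ close enough to 1.

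**Lemma 3.2.** *For every $\eta>0$ we have $E_m\le\eta\bar E_m+K_\eta\|\alpha_m\|_{C^0}$.*

**Proof.** Let $J$ be a hole of level $m$ and depth $k$, at distance $r\lesssim\theta^k$ from $U$. By (1.2), the variation of the rescaled nonlinearity of $f|J$ has $C^1$ norm at most
$$K\epsilon_J\big(|(\log\epsilon_J)^\cdot|+r+|\dot r|\big).$$
Lemma 3.1 for $fJ\subset C_k$, together with the power law, bounds this by
$$K\epsilon_J\Big(\sum_{i=k}^mE_i+\theta^k\Big(1+\sum_{i=n_0}^mE_i\Big)\Big).$$
Holes with $fJ\not\subset C_{n_0}$ obey the same bound, since they are images of holes in $C_{n_0}$ under boundedly many iterates away from $U$.

By Lemma 2.2(1), the sum over $J$ is $\lesssim\bar E_m$. The last factor of $\hat\Phi$ varies in $C^3$ at rate $\lesssim\theta^m(1+\sum_{i\le m}E_i)$. The Composition Lemma now gives $\|\dot{\hat\Phi}\|_{C^3}\lesssim\bar E_m$. Here the $O(1/r)$ fourth derivative of the last factor is multiplied by a variation which vanishes at the endpoint.

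Finally, interpolate $\|\dot{\hat\Phi}\|_{C^2}$ between $C^0$ and $C^3$. $\Box$

### 3.2 An invariant vector field

Fix $n$ and use the coordinate of level $n$. Put
$$\ell_m=\frac{|C_m|}{|C_n|},\qquad M_n=\max_{n\le m\le N}\frac1{m-n+1}\sum_{i=n}^mE_i .$$
For a field $v$ and a small $\delta>0$, measure how far $v$ is from linear at the scale $\ell_m$ by
$$W_m(v)^2=\inf_{\kappa\in\mathbf R}\int_{\delta\ell_m\le|x|\le\ell_m}\Big|\frac{v(x)}x-\kappa\Big|^2\frac{dx}{|x|}.$$

**Proposition 3.** *There is a continuous field $v$ on $C_n$ such that $v=\psi_n^*v+\alpha_n$ inside $A_n$ and $B_n$, and*
$$\sum_{m=n}^NW_m(v)^2\le K_\delta M_n^2 .$$

**Proof.** We drop the index $n$ from $\psi,\alpha,M$.

*Step 1: the iteration.* Extend $\alpha$ to a compactly supported field of $C^2$ norm $\lesssim M$. Extend the maps $\Phi_\pm$ of the branches $\psi=\pm\Phi_\pm^\nu$ beyond their holes, keeping the $C^3$ bounds. Take smooth cutoffs $\chi_\pm$ which equal 1 near these holes and are supported in their $\varepsilon$-neighborhoods. The small constant $\varepsilon$ is fixed in Step 3.

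For a field with $v(0)=0$, put $u_\pm(\tau)=v(\pm e^\tau)/(\pm e^\tau)$. Define
$$V_\pm(x)=\frac x\nu\cdot\begin{cases}u_\pm(\nu\log x),&x>0,\\(\omega*u_\pm)(\nu\log|x|),&x<0,\end{cases}\qquad\omega(\tau)=\frac1{2\pi\nu\cosh(\tau/2\nu)}.\tag{3.2}$$
The kernel $\omega$ has integral 1, and $|\omega'|\le\omega$. On the holes we have $\Phi_\pm^*V_\pm=\psi^*v$. The second line of (3.2) continues this field into the flat spot.

Let $v^0$ be a $C^2$ field which equals $\alpha$ outside $C_n$ and gives the true velocity of every endpoint of a hole of level $N$. Define
$$v^{k+1}=\alpha+\sum_\pm\chi_\pm\Phi_\pm^*V_\pm(v^k).$$
All $v^k$ give the true velocities of these endpoints. In particular $v^k(0)=0$.

Write $v^k=z^k+w^k$, where $z^k$ is produced by the same iteration with $V_\pm=0$ on $x<0$.

*Step 2: the fields $z^k$.* On each gap of level at most $N$, the sequence $z^k$ is eventually equal to a field $z$. On $G_n$ this field has Lipschitz constant $\lesssim M$.

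Let $P$ be a gap of level $m>n$, and let $P'=\psi P$. Let $L_P$ be the affine field with the true velocities at the ends of $P$. By Lemma 3.1,
$$|L_{P'}'|+|L_{P'}(y)/y|\lesssim(m-n+1)M\quad\text{on }P'.$$
Moreover, with $y=\psi(x)$,
$$(\psi^*L_{P'})'=L_{P'}'-\frac{\psi\psi''}{\psi'^2}\cdot\frac{L_{P'}(y)}y,$$
and $\psi\psi''/\psi'^2$ is Lipschitz. The field $\psi^*L_{P'}+\alpha-L_P$ vanishes at both ends of $P$. So its Lipschitz constant is at most
$$K(m-n+1)M\Big(|P|+\min\Big(1,\int_{P'}\frac{dy}{|y|}\Big)\Big).$$

The brackets add up to $K(m-n+1)$ along the orbit of $P$. By (1.3), an iterated pullback at most triples the Lipschitz constant of a field vanishing at both ends. Therefore
$$|z'|\lesssim(m-n+1)^2M\quad\text{on gaps of level }m.\tag{3.3}$$

It remains to treat the holes of level $N$. Put $M'=(N-n+1)^2M$ and pass to the coordinate of level $N$. Here $\psi_NA_N=B_N$ and $\psi_NB_N=\overline{G_N}\cup A_N$. The map $\Psi=\psi_N^2$ sends a definite proper part of $B_N$, with endpoint 0, onto $B_N$. It has a superattracting fixed point at 0.

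Since $(\Psi')^{-1/2}$ is convex, $\Psi$ has exactly one other fixed point $p$, and $p$ is repelling. The same holds for $C^2$ limits of such maps, so the bounds are uniform. Within $K(1+|\log|x-p||)$ steps, the orbit of $x$ either leaves the domain of $\Psi$ or enters a fixed small neighborhood of 0.

Up to a fixed shift of the index $k$, the fields obey $z=\Psi^*z+\tilde\alpha$, where $\tilde\alpha(0)=0$ and $\|\tilde\alpha\|_{C^2}\lesssim M'$. On the rest of $B_N$ they are Lipschitz with constant $\lesssim M'$, by (3.3). Near 0, the function $u=z/x$ satisfies
$$u(x)=\Big(\frac1\nu+O(x)\Big)u(\Psi x)+O(M'),\qquad xu'(x)=\Psi(x)u'(\Psi x)+O\big(|x|(M'+\sup|u|)\big).$$
So near 0 the initial field is forgotten, and the limit has $|u|+|z'|\lesssim M'$. Away from 0 the limit is $O(M')$, and each step changes $z'$ by $O(M')$. Thus
$$|z'|\lesssim M'(1+|\log|x-p||).$$
The fields $z^k$ obey the same bound with a constant depending on $v^0$. By dominated convergence they converge in $H^1$.

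Every hole of level $N$ is mapped onto a half of $C_N$. The argument used for (3.3) therefore shows that $z'$ has quadratic mean $\lesssim M'$ on each such hole.

Now sum over levels, using Lemma 2.2(1). Put
$$T=\log(1/\ell_N),\qquad\Omega(\tau)=(\Lambda+\min(|\tau|,T))^2,$$
where $\Lambda$ is a large constant. We obtain
$$\limsup_k\|z^k\|_{H^1}\lesssim M,\qquad\limsup_k\,\sup_x\frac{|z^k(x)|}{|x|\,\Omega(\log|x|)}\lesssim M.\tag{3.4}$$

*Step 3: the fields $w^k$.* Let $Y_k=\sup|u_\pm|/\Omega$, computed for $v^k$.

The field $w^k$ is created just outside $C_n$. It is then copied near the ends of $G_n$, and from there into the preimages $P$ of $G_n$. Each such $P$ maps diffeomorphically onto $G_n$, because 0 lies in no gap.

For $x\in P$ let $d=\operatorname{dist}(x,\partial P)$, and let $y$ be the image of $x$ in $G_n$. The hyperbolic metric and (1.3) give
$$|w^k(x)|\le\frac{1+K\varepsilon}\nu\,d\,(\omega*|u|)(\tau),\qquad|(w^k)'(x)|\lesssim(\omega*|u|)(\tau).\tag{3.5}$$
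Here $u$ belongs to an earlier field $v^j$, and $\tau=\nu\log\operatorname{dist}(y,\partial G_n)+O(1)$.

Let $m$ be the level of $P$, with $m=N$ for gaps inside holes of level $N$. We claim that
$$\min(|\tau|,T)\le\log(1/\ell_m)+\nu\log(|P|/d)+K.\tag{3.6}$$
This is trivial for $m=N$. Otherwise, each end of $P$ belongs to a hole of level $m$ and length $\lesssim|P|$. That end reaches $\partial U$ along at most two towers. A neighborhood of it, of size comparable to the hole, is carried with bounded distortion onto one of size $\approx|C_m|^{1/\nu}$. Hence $x$ enters $U$ at distance $\gtrsim|C_m|^{1/\nu}d/|P|$ from $\partial U$. The same distortion bound for $G_n$ now gives (3.6). Outside $C_n$, both (3.5) and (3.6) hold with $m=n$, $|P|=1$ and $d=\operatorname{dist}(x,C_n)$.

If $x\in C_i\setminus C_{i+1}$ with $i<N$, then $|x|\approx\ell_i$ and $|P|\lesssim\theta^{m-i}\ell_i$. So (3.6) implies
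$$\min(|\tau|,T)\le\min(|\log|x||,T)+K\log(|x|/d)+K.$$
This also holds trivially for $x\in C_N$. We have $d\le|x|$, and for large $\Lambda$ the factor $d/|x|$ in (3.5) absorbs the logarithm. Also $\omega*\Omega\le(1+K/\Lambda)\Omega$. Consequently
$$\frac{|w^k(x)|}{|x|\,\Omega(\log|x|)}\le\frac{(1+K\varepsilon)(1+K/\Lambda)}\nu\,Y_j\le\frac34Y_j,$$
once $\varepsilon$ is small and $\Lambda$ is large.

Together with (3.4), this shows that $Y_k$ is bounded. The gaps which need many steps to reach $G_n$ have small total length and stay away from 0. Their contribution is therefore negligible, and on the remaining gaps $j\to\infty$ with $k$. It follows that $\limsup Y_k\lesssim M$.

Integrating the second bound of (3.5), with (3.6) and Lemma 2.2(1), gives $\limsup\|w^k\|_{H^1}\lesssim M$.

*Step 4: the energy balance.* We need $H^1$ bounds for $V_\pm(v^k)$ on $\Phi_\pm(\operatorname{supp}\chi_\pm)$. For $x>0$ they follow from the bounds on $v^k$ and $v^{k+1}$. For $x<0$ they follow from the bound on $Y_k$.

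By Lemmas A.1 and A.2, every $v^k$ has finite energy $\mathcal E$, and
$$\mathcal E(v^{k+1})\le\mathcal E(v^k)-\Gamma(v^k)/K+KM^2+o(1).$$
The energy is non-negative. So the averages of $\Gamma(v^k)$ over $k$ have upper limit $\lesssim M^2$. By (A.1), $\sum_mW_m^2\le K_\delta\Gamma$.

Let $v$ be a uniform limit point of the averages of the $v^k$. It solves the required equation. The bound follows because each $W_m^2$ is convex and continuous. $\Box$

### 3.3 Proof of Proposition 2

Take $v$ from Proposition 3. In the coordinate of level $m\ge n$ it becomes
$$v_m(y)=v(\ell_my)/\ell_m-y\,\dot\ell_m/\ell_m .$$
The branches of $\psi_m$ are iterates of $\psi_n$. Hence $\alpha_m=v_m-\psi_m^*v_m$.

Let $\kappa y$ be the best linear approximation to $v_m$ in the definition of $W_m$. Put
$$\beta=\alpha_m-\kappa(y-\psi_m/\psi_m').$$
Off the set where $|y|<\delta$ or $|\psi_m|<\delta$, the $L^2$ norm of $\beta$ is at most $K_\delta W_m$. Therefore
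$$\|\beta\|_{C^0}\le K\delta^{1/\nu}\|\beta\|_{C^1}+K_\delta W_m .$$

The field $\alpha_m$ takes equal values at the two ends of $C_m$, because $C_m$ has constant length in its own coordinate. Hence $|\kappa|\le2\|\beta\|_{C^0}$. For small $\delta$ we conclude that $\|\alpha_m\|_{C^0}\le K\delta^{1/\nu}E_m+K_\delta W_m$. With Lemma 3.2 and a suitable $\delta=\delta(\eta)$, this gives
$$E_m\le\eta\bar E_m+K_\eta W_m .$$

Put $R_n=\sum_{m=n}^N\bar E_m^2$. By the definition of $\bar E_m$ we have $R_n\lesssim\bar E_n^2+\sum_{m\ge n}E_m^2$. Choosing $\eta$ small and using Proposition 3, we get $R_n\lesssim\bar E_n^2+M_n^2$. For every $p$,
$$M_n^2\le\sum_{n\le m<n+p}E_m^2+R_n/p .$$
Fix $p$ large. Then $R_n\le K(R_n-R_{n+p})$, so $R_n$ decays exponentially.

Finally, $R_{n_0}\le K(R_{n_0}-R_{n_0+p})$, and the right side involves only a fixed number of levels. It is bounded when $w_0$ is long enough, because $|t_w'|\le K$. $\Box$

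**Corollary 3.3.** *Let $f$ and $\tilde f$ be maps with $s=0$ and $s=1$ and the same infinite sequence of digits beginning with $w_0$. Then:*

1. *Corresponding holes have comparable lengths.*
2. *The ratios $\zeta_n=|\psi_nB_n|/|\psi_nA_n|$ satisfy $|\tilde\zeta_n-\zeta_n|\le K\theta^n$.*
3. *The geometric scalings satisfy $\tilde\sigma(n)/\sigma(n)=1+O(\theta^n)$.*

**Proof.** By Proposition 2 and Lemma 3.1, $(\log|J|)^\cdot$ is bounded for all holes $J$. The quantities $\zeta_n$, $|C_{n+1}|/|C_n|$ and $|\psi_n(c)-c|/|C_n|$ are $\approx1$ for $n<N$, and they vary at rate $O(\theta^n)$. Integrate over $s$, with $w$ the first $N$ digits, and let $N\to\infty$. For 3, use also the power law at $\partial U$. $\Box$

## 4 Scalings in the parameter space

### 4.1 Cylinders

Fix $s$. For a word $w$ of length $n$, let $P_w$ be the set of $t$ whose first $n$ digits are $w$. By (3.1) it is a half-open interval. At its closed end, $c$ is the inner endpoint of $B_n$. At its open end, $c$ reaches the outer endpoint of $A_n$ and has period $q_n$.

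The side of the open end alternates with $n$. The closed end of $P_{wa}$ is the open end of $P_{w(a+1)}$.

**Lemma 4.1.** *Put $\Sigma_n=\sum_{j<q_n}|f^jA_n|^{-1}$. On $P_w$ we have*
$$|\partial_t\zeta_n|\approx\Sigma_n\approx|P_w|^{-1},\qquad|\partial_t^2\zeta_n|\lesssim|P_w|^{-2}.$$
*Also $|P_{wa}|\approx a^{-3}|P_w|$, and $|P_{ww'}|\le K\theta^k|P_w|$ if $w'$ has length $k$. All $P_{wa}$ are at distance $\gtrsim|P_w|$ from the open end of $P_w$.*

**Proof.** Let $e$ be the outer endpoint of $A_n$, and put $S_n=\partial_t(c-e)$. By (3.1) and bounded distortion, $S_n\approx|A_n|\Sigma_n$. Note that $\Sigma_{n-1}\le\Sigma_n$.

The two halves of $C_n$ change in opposite senses, at rates $S_n$ and $S_{n-1}$. So
$$|\partial_t\zeta_n|=\frac{S_n+\zeta_nS_{n-1}}{|\psi_nA_n|}\approx\Sigma_n .$$
The point $f^je$ moves with speed $\lesssim|f^jA_n|\Sigma_n$. Since $\sum\epsilon_J\le K$, it follows that $|\partial_t\log Df^j(e)|\lesssim\Sigma_n$. Thus $|\partial_t\log S_n|\lesssim\Sigma_n$, and $|\partial_t^2\zeta_n|\lesssim|\partial_t\zeta_n|^2$.

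The function $\zeta_n$ runs from 0 at the open end to a value $\approx1$. So it has bounded distortion, and the displayed estimates follow.

The tower of $A_{n+1}$ passes through the tower of $A_n$ once from each $\Delta_i$, $1\le i\le a$, and ends with the tower of $B_n$. Lemma 2.2(3) then gives $\Sigma_{n+1}\approx a^3\Sigma_n$. Lemma 2.2(1) gives $\Sigma_n\le K\theta^k\Sigma_{n+k}$. Finally, $\zeta_n\approx1$ whenever level $n+1$ is defined, by Proposition 1. $\Box$

### 4.2 Proof of Theorem 1

Suppose first that the two families are $f_{0,t}$ and $f_{1,t}$. On the irrational parameters of $P_{w_0}$, define $H$ by matching rotation numbers.

By Lemma 4.1 and Corollary 3.3(1), $|\tilde P_w|\approx|P_w|$. For irrational $t\in P_{wa}$ and $t'\in P_{wa'}$ with $a<a'$, Lemma 4.1 gives
$$|t-t'|\approx\sum_{i=a}^{a'}|P_{wi}|.\tag{4.1}$$
So $H$ is bi-Lipschitz. Extend it by continuity, and then affinely over the intervals of constant rotation number.

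Now assume $\log a_n=o(n)$. Let $P_n$ be the cylinder of length $n$ containing $t_0$. Then $|P_{n+1}|\ge e^{-o(n)}|P_n|$. Because the open ends alternate, $\operatorname{dist}(t_0,\partial P_n)\gtrsim|P_{n+1}|$.

Fix $\theta$ as in Corollary 3.3, and put $\gamma_n=\partial_t\zeta_n(t_0)/\partial_t\tilde\zeta_n(\tilde t_0)$. Let $n$ be large, and let $t$ be irrational with
$$\eta:=|t-t_0|/|P_n|\in[\theta^{2n/3},\theta^{n/3}].$$
Then $t\in P_n$. The increment $\zeta_n(t)-\zeta_n(t_0)$ has size $\approx\eta$, and it equals its linear approximation up to a factor $1+O(\eta)$. The same holds in the second family. By Corollary 3.3(2), the two increments differ by $O(\theta^n)$. Hence
$$\frac{H(t)-H(t_0)}{t-t_0}=\gamma_n\big(1+O(\theta^{n/3})\big).\tag{4.2}$$

Some parameter qualifies for both $n$ and $n+1$. To find it, take the first $m$ with $|P_m|\le\theta^{n/2}|P_n|$, and note that $m\le Kn$. Then take an irrational $t$ in a cylinder of length $m+1$ inside $P_m$ and adjacent to $P_{m+1}$.

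It follows that $\gamma_{n+1}/\gamma_n=1+O(\theta^{n/3})$, so $\gamma_n$ converges. Every irrational $t\ne t_0$ close to $t_0$ qualifies for some large $n$. Thus the difference quotient converges along irrational parameters. It then converges along all parameters, since $H$ is affine in between.

For bounded type, a parameter which qualifies for $n$ has $|t-t_0|\ge K^{-n}$. Also, there are irrational parameters on both sides of $t_0$ at every scale. So (4.2) gives the Hölder remainder.

For general families, first conjugate one by a fixed diffeomorphism so that the flat spots agree. Put $f=f_{t_0}$ and $\tilde f=\tilde f_{\tilde t_0}$. Apply the case just proved to the three paths
$$f_{t_0+st}+(1-s)t,\qquad(1-s)f+s\tilde f+t,\qquad\tilde f_{\tilde t_0+st}+(1-s)t,$$
and compose the resulting maps. Corollary 3.3(3) also passes along this chain. $\Box$

### 4.3 Proofs of Theorems 2 and 3

**Shifting the digits.** Let $t_0$ be irrational and fix $n\geq1$. For $t$ near $t_0$, choose a smooth family of circle diffeomorphisms $\Theta_t$ equal to $f_t^{q_n-1}$ near $A_n$ and to $f_t^{q_{n-1}-1}$ near $B_n$. We can arrange that $\partial_t\Theta_t\ge0$ at $t_0$.

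Then $g_t=\Theta_t\circ f_t$ is a monotone family near $t_0$. The map $\Theta_t$ conjugates level $n$ of $f_t$ to level 0 of $g_t$. So the digits of $g_t$ are those of $f_t$ with the first $n$ removed.

**Proof of Theorem 2.** Let $D(\rho)$ be the limit of the dimension of the set of irrational parameters in shrinking neighborhoods of the parameter with rotation number $\rho$. By Theorem 1 it does not depend on the family. It is unchanged by a reflection and by a shift of the digits.

Given $\rho$ and $\rho'$, follow a long initial word of $\rho$ by the digits of $\rho'$. This produces numbers tending to $\rho$, so $D(\rho)\ge D(\rho')$. Hence $D$ is a constant. By a countable covering, it is the dimension for every family.

By Lemma 4.1, the ratios $x_a=|P_{wa}|/|P_w|$ satisfy $x_a\approx a^{-3}$ and $\sum x_a\le\theta$. So $\sum x_a^\beta\le1$ for some $\beta<1$, uniformly in $w$. This gives $D<1$.

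Since $\sum1/a$ diverges, there are $a_*$ and $\beta>1/3$ such that $\sum_{a\le a_*}x_a^\beta\ge1$ for all $w$. The mass distribution principle [4], with the separation (4.1), gives $D\ge\beta>1/3$. $\Box$

**Proof of Theorem 3.** The interval $I_n$ contains the part of $P_n$ next to its open end which is free of irrational parameters. It lies inside $P_{n-2}$. So $|I_n|\approx|P_n|$, and $I_n$ is within $K|P_n|$ of $t_0$. By Theorem 1, for any two families the ratio $|\tilde I_n|/|I_n|$ converges exponentially to a positive limit.

Apply this to $f_t$ and its shift by one digit, reflected in both $x$ and $t$. We find that $|I_{n+1}|/|I_n|$ converges exponentially. For the same pair, Corollary 3.3(3) gives $\sigma(n+1)/\sigma(n)=1+O(\theta^n)$. So both limits exist. Comparing two arbitrary families shows that they are universal.

It remains to compare the limits. Put $s_n=\sum_{j<q_n}1/Df^j(c)$. By Lemma 4.1,
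$$|I_n|\approx|C_n|/s_n\approx\operatorname{dist}(f^{q_n}U,U)^\nu/s_n .$$
We have $Df^{q_n}(c)\approx1$, and both $c$ and $f^{q_n}c$ lie in $A_{n-1}$. Bounded distortion gives $s_{n+1}\ge s_n+s_{n-1}/K$. Thus $s_n$ grows exponentially, and $\delta<\sigma^\nu$. $\Box$

## Appendix A

For functions on the line put
$$\mathcal D(g)=\frac1{2\pi}\iint\frac{|g(x)-g(y)|^2}{(x-y)^2}\,dx\,dy,\qquad\mathcal E(v)=\mathcal D(v').$$
By Douglas's formula [1], $\mathcal D(g)$ is the Dirichlet integral of the harmonic extension of $g$ to the upper half-plane.

Let $v$ have compact support and finite energy, with $v(0)=0$. Define $u_\pm$ and $V_\pm$ as in (3.2), and put $u_e=(u_++u_-)/2$ and $u_o=(u_+-u_-)/2$. With hats now denoting Fourier transforms, let
$$\Gamma(v)=\int\big(\min(1,k^2)|\hat u_e|^2+|\hat u_o|^2\big)\,dk .$$
Here $u_e$ is taken modulo constants, so $|\hat u_e|$ means $|\widehat{u_e'}/k|$. By Plancherel's theorem, for every $L$,
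$$\iint_{|\tau-\tau'|\le L}|u_e(\tau)-u_e(\tau')|^2\,d\tau\,d\tau'+\int u_o^2\,d\tau\le K_L\Gamma(v).\tag{A.1}$$

**Lemma A.1.** *If $\nu>2$, then $\mathcal E(V_+)+\mathcal E(V_-)\le\mathcal E(v)-\Gamma(v)/K$, where $K$ depends only on $\nu$.*

**Proof.** The logarithm maps the half-plane onto a strip of width $\pi$. On its two sides, $v'$ becomes $u_\pm+u_\pm'$. Solving the Dirichlet problem in the strip gives
$$\mathcal E(v)=\frac1\pi\int k(1+k^2)\Big(\tanh\frac{\pi k}2\,|\hat u_e|^2+\coth\frac{\pi k}2\,|\hat u_o|^2\Big)dk .$$

We have $\hat\omega(k)=1/\cosh(\pi\nu k)$. So the continuation in (3.2) is the one for which the harmonic extension of $V_\pm'$ has zero normal derivative on the negative axis. The multiplier for this mixed problem is $k\tanh\pi k$. After the change of variable by $\nu$,
$$\mathcal E(V_+)+\mathcal E(V_-)=\frac1\pi\int k(k^2+\nu^{-2})\tanh(\pi\nu k)\big(|\hat u_e|^2+|\hat u_o|^2\big)dk .$$

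The multipliers of $|\hat u_o|^2$ differ by at least $\frac34k\coth(\pi k/2)$, which is bounded below. Those of $|\hat u_e|^2$ differ by
$$m(k)=k\Big((1+k^2)\tanh\frac{\pi k}2-(k^2+\nu^{-2})\tanh\pi\nu k\Big).$$
This function is even. It is asymptotic to $\pi(\frac12-\frac1\nu)k^2$ at zero and to $(1-\nu^{-2})k$ at $+\infty$. So it suffices to show that $m(k)>0$ for $k>0$.

The function $(1+x^{-2})\tanh\pi x$ is strictly decreasing, because $2\pi x/\sinh2\pi x<2/(1+x^2)$. Hence $m(k)$ increases strictly with $\nu$, and we need only check that $m\ge0$ for $\nu=2$.

For $k\ge\frac12$ it is enough that $2(1+k^2)/(e^{\pi k}+1)\le\frac34$. The left side is decreasing, and it is less than $0.44$ at $k=\frac12$.

For $k\le\frac12$ put $h=\tanh(\pi k/2)$, so that $h\ge k$. Since $\tanh2\pi k=4h(1+h^2)/(1+6h^2+h^4)$, the required inequality is
$$(1+4k^2)(1+h^2)\le(1+k^2)(1+6h^2+h^4).$$
This follows from $h\ge k$ on expanding both sides. $\Box$

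**Lemma A.2.** *Let $\chi_\pm$ be smooth cutoffs with values in $[0,1]$, supported in disjoint compact intervals $J_\pm$. Let $\Phi_\pm$ be $C^3$ diffeomorphisms on these intervals. Then*
$$\mathcal E\Big(\alpha+\sum\chi_\pm\Phi_\pm^*V_\pm\Big)\le\sum\mathcal E(V_\pm)+K\Big(\|\alpha\|_{H^2}^2+\sum\|V_\pm\|^2_{H^1(\Phi_\pm J_\pm)}\Big).$$
*The constant depends only on the $C^3$ bounds for $\chi_\pm$, $\Phi_\pm$ and $\Phi_\pm^{-1}$, and on the lengths and separation of the intervals.*

**Proof.** The derivative of $\chi\Phi^*V$ is
$$\chi g+(\chi/\Phi')'\,V\circ\Phi,\qquad g=V'\circ\Phi .$$
The second term is bounded in $H^1$ by $K\|V\|_{H^1}$. The bilinear form of $\mathcal D$ is bounded on $L^2\times H^1$. So this term and $\alpha'$ contribute only to the error. The same is true of the cross term between the two separated supports, where the kernel is bounded.

For the main term use the identity
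$$|\chi_xg_x-\chi_yg_y|^2=\chi_x\chi_y|g_x-g_y|^2+(\chi_x-\chi_y)(\chi_xg_x^2-\chi_yg_y^2).$$
The principal value $\int(\chi_x-\chi_y)(x-y)^{-2}dy$ is bounded. So the last term contributes at most $K\|g\|_{L^2}^2$.

In the first term, change variables by $\Phi$. The function
$$\frac{\Phi'(x)\Phi'(y)}{(\Phi x-\Phi y)^2}-\frac1{(x-y)^2}$$
is bounded for $\Phi$ of class $C^3$. Hence $\mathcal D(\chi g)\le\mathcal D(V')+K\|g\|_{L^2}^2$. $\Box$
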